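\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm}

\newcommand{\bbeta}{\boldsymbol{\beta}}
\newcommand{\bepsilon}{\boldsymbol{\epsilon}}
\newcommand{\by}{{\bf y}}
\newcommand{\rank}{{\rm rank}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{assumption}{Assumption}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\begin{document}

\title{\bf THE COMPUTATIONAL LIMITS OF MODEL SELECTION IN GAUSSIAN REGRESSION}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If at most $k$ of $p$ predictors are active, exhaustive model selection has
quadratic risk $O(\sigma^2k\ln p)$ whatever the design. We show that none of this
guarantee survives in polynomial time, assuming the standard worst-case hardness
of finding cliques of a fixed size. For every $\delta>0$ and every polynomial-time
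model selector there is a constant $k$ such that, on some Gaussian designs with
$n\le p\le n^{1+\delta}$, its risk is at least $(n-1)\sigma^2$. The saturated
model has risk $n\sigma^2$. No restriction is placed on the size of the selected
model. The result follows from an optimal inapproximability theorem: it is hard to
tell linear systems that have a solution with a constant number of nonzero entries
from those that have no approximate solution with $p^{1-\delta}$ nonzero entries.
\end{abstract}

\section{Introduction} \label{sec:intr}
Suppose that we observe
\begin{equation}
\by=X\bbeta+\bepsilon, \label{eq:model}
\end{equation}
where $X$ is an $n\times p$ design matrix, $\bepsilon\sim N({\bf 0},\sigma^2I_n)$
with a known $\sigma$, and the unknown $\bbeta\in\mathbb{R}^p$ has at most $k$
nonzero entries. A model selector picks a set of predictors $\hat M$ and estimates
the mean $X\bbeta$ by the least squares fit $X\hat{\bbeta}_{\hat M}$.

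The statistical side of this problem is well understood. Least squares with a
suitable complexity penalty has risk of order at most $\sigma^2k(\ln(p/k)+1)$,
however strongly the predictors are correlated (Birg\'e \& Massart, 2001).
Abramovich \& Grinshtein (2010) obtained such penalties from priors on the model
size. They proved that the resulting MAP selector is adaptively minimax for
nearly-orthogonal designs, and that multicollinearity can even lower the risk.
Their selector searches through all models, and they suggested stochastic search
(George \& McCulloch, 1993) as a practical substitute. Greedy and convex methods
are other substitutes, but their guarantees need conditions on the design
(e.g., Bickel, Ritov \& Tsybakov, 2009). This raises a basic question. Without such
conditions, how good a model can be found in polynomial time?

The known answers leave a wide gap. Finding the sparsest solution of a linear
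system is NP-hard (Natarajan, 1995). Zhang, Wainwright \& Jordan (2014) derived
a risk lower bound for efficient estimators with at most $k$ nonzero entries. Gupte
\& Vaikuntanathan (2021) and Gupte, Vafa \& Vaikuntanathan (2024) gave
fine-grained and lattice-based bounds for sparse outputs. A selector, however, is
free to take a larger model and pay for it in variance. The closest earlier result
allowing for this is due to Foster, Karloff \& Thaler (2015), who extended the
work of Amaldi \& Kann (1998) to noisy data. Unless NP has randomized
quasi-polynomial algorithms, they rule out good models of size
$k\cdot2^{\ln^{1-\delta}p}$, on instances where $k$ itself is large. Lin, Mirrokni
\& Woodruff (2026) give a conditional bound on the inflation of the model size in
terms of the restricted condition number. None of these results excludes an
efficient selector whose risk on every design is, say, $\sigma^2k^2p^{0.01}$.

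In this paper we close the gap. Under a standard worst-case assumption, every
efficient selector is, on some designs, no better than using all the predictors.
This happens already for a constant $k$ and $p\le n^{1+\delta}$. The gap between
the minimax risk and the efficiently attainable one is therefore exponential:
$\ln n$ against $n$.

The main step concerns linear systems. We show that a solution with $k=O(1)$
nonzero entries cannot be efficiently replaced by one with $p^{1-\delta}$ nonzero
entries. To our knowledge no polynomial factor was known over the reals. For the
analogous problem over finite fields with $k$ as a parameter, the known factors
were constant or polylogarithmic (Bhattacharyya {\em et al.}, 2021; Li, Lin \&
Liu, 2024). OpenAI (2026) obtained a polynomial factor under NP-hardness for binary
codes, with solutions of polynomially growing weight, by an argument in
characteristic two.

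Section \ref{sec:eff} defines efficient selectors and states the complexity
assumption. Section \ref{sec:sparse} presents the result on linear systems, and
Section \ref{sec:risk} turns it into risk bounds for fixed and Gaussian designs.
Section \ref{sec:comp} shows that the exponents are optimal and discusses
particular algorithms. Section \ref{sec:disc} sums up and lists what remains open.
The proofs are collected in the Appendix.

\section{Efficient model selection procedures} \label{sec:eff}
For $M\subseteq[p]=\{1,\ldots,p\}$, let $X_M$ consist of the columns indexed by
$M$, and let $P_M$ be the projector onto their span. The risk of least squares in
a given model $M$ is
\begin{equation}
R(M)=\|X\bbeta-P_MX\bbeta\|^2+\sigma^2\,\rank(X_M). \label{eq:R}
\end{equation}
The true model has $R(M)\le k\sigma^2$, and the saturated one has
$R(M)\le\min(n,p)\sigma^2$.

We consider both fixed integer designs and Gaussian designs, whose rows are
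independent $N({\bf 0},\Sigma)$ vectors with a rational $\Sigma$. The selector is
told $k$, $\sigma$ and, in the second case, $\Sigma$. It reads the real-valued data
rounded to polynomially many binary places, the polynomial being its own choice.

\begin{definition} \label{def:eff}
A possibly randomized model selector is efficient if its running time is at most
$f(k)$ times a polynomial in the length of its input. The function $f$ is
arbitrary, and the degree of the polynomial does not depend on $k$.
\end{definition}

Every polynomial-time procedure is efficient in this sense. Exhaustive search,
which takes about $p^k$ steps, is not. We assume that the same distinction cannot
be removed for cliques.

\begin{assumption}[C]
There is no constant $C$ such that, for every fixed $r$, some randomized algorithm
with error probability at most $1/3$ decides in time $O(N^C)$ whether a graph on
$N$ vertices contains a clique of size $r$.
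\end{assumption}

This is the randomized, non-uniform version of the conjecture
${\rm FPT}\neq{\rm W[1]}$, the basic hypothesis of parameterized complexity. It
follows from the randomized exponential time hypothesis (see Chen {\em et al.},
2006). It concerns worst-case graphs and involves no planted or cryptographic
distribution.

\section{Sparse solutions of linear systems} \label{sec:sparse}
The following theorem is unconditional. As usual, $\|x\|_0$ is the number of
nonzero entries of $x$.

\begin{theorem} \label{th:gap}
For every $0<\delta<1$ there is $C_0(\delta)$ with the following property. For
every $r\ge3$ there are integers $k,C_1$ and a randomized algorithm, running in time
$O(N^{C_0})$, that maps a graph on $N$ vertices to a matrix
$A\in\{0,\pm1\}^{m\times p}$, a vector $b\in\{0,1\}^m$ and an integer $K$. These
satisfy $\max(m,N)\le p$ and $p^{1-\delta}\le K\le p$, and:
\begin{enumerate}
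\item If the graph has an $r$-clique, then $Ax=b$ for some integer vector $x$ with
$\|x\|_0\le\|x\|_1\le k$.
\item If it has none, then with probability tending to one as $N\to\infty$,
$$
\|Ax-b\|\ge p^{-C_1}\quad\mbox{for all }x\in\mathbb{R}^p\mbox{ with }\|x\|_0\le K.
$$
\end{enumerate}
\end{theorem}

The essential point is that the exponent $C_0$ does not depend on $r$.

The construction has two steps. A clique $(v_1,\ldots,v_r)$ can be written as the
tensor $e_{v_1}\otimes\cdots\otimes e_{v_r}$, but such tensors have $N^r$
coordinates. We compress each factor by a random matrix $H$ with about $N^{1/r}$
rows and a constant number of ones per column. The compressed tensor has $O(N)$
coordinates, and a constant number of them are nonzero. For each pair of factors,
the unknowns describe the same tensor with these two factors left uncompressed and
supported on the edges of the graph. A sparse solution involves few vertices. On
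few vertices $H$ is injective, so all the factors can be decompressed at once and a
clique appears. This yields a gap between a constant and $N^{1/(2r)}$.

The second step raises the gap to $p^{1-\delta}$. Replacing each unknown by a copy
of the whole system would square the gap, but also the dimension. We hash the
unknowns first and attach copies only to the hash values. The gap is then
multiplied at each round, while the dimension grows only additively.

Several ingredients are classical. Expanders were used for sparse recovery by
Sipser \& Spielman (1996) and Berinde {\em et al.} (2008), and in the presence of
erasures by Kelner {\em et al.} (2022). Factorwise compression appears in Duarte \&
Baraniuk (2012). Amplification by self-composition goes back to Arora {\em et al.}
(1997). Random gadgets were brought into parameterized inapproximability by Lin
(2018). Recovering a true solution from short consistent lists is also the theme
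of Guruswami, Ren \& Sandeep (2024) and of OpenAI (2026). What is new here is the
pair of constructions described above.

\begin{remark}
For exact solutions, the proof uses only that $\|Hx\|_0\ge\|x\|_0$ for sparse $x$.
This follows from the expansion property (\ref{eq:exp}) over any field, by counting
the rows that meet the support of $x$ exactly once. Hence the gap between $k$ and
$p^{1-\delta}$ also holds for the nearest codeword problem over every finite field.
\end{remark}

\section{Lower bounds for the risk} \label{sec:risk}
\subsection{Fixed design}
We first measure the selected model by its risk (\ref{eq:R}).

\begin{theorem} \label{th:fixed}
Let Assumption (C) hold, let $0<\delta<1$, and let $\hat M$ be an efficient selector.
There are constants $k$ and $C$ such that, for arbitrarily large $p$, one can find
$X\in\{0,\pm1\}^{n\times p}$ with $n\le p$, and $\bbeta$ with $\|\bbeta\|_0\le k$
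and $\|\bbeta\|_1\le\sigma p^C$, for which
$$
P\left\{R(\hat M)\ge\sigma^2p^{1-\delta}\right\}\ge1-1/p.
$$
\end{theorem}

Thus a model of constant risk exists, the signal-to-noise ratio is polynomial, and
yet the selected model is nearly as bad as the saturated one. Taking $\hat M$ to be
the support of an estimator shows that shrinking the coefficients does not help.

\begin{corollary} \label{cor:est}
Under Assumption (C), for any efficient estimator $\hat{\bbeta}$ there are
instances as in Theorem \ref{th:fixed} on which, with probability at least $1-1/p$,
$$
\|X\hat{\bbeta}-X\bbeta\|^2+\sigma^2\|\hat{\bbeta}\|_0\ge\sigma^2p^{1-\delta}.
$$
\end{corollary}

\subsection{Gaussian design}
Since $\hat M$ depends on the noise, the actual risk of $X\hat{\bbeta}_{\hat M}$
may be smaller than $ER(\hat M)$. The next theorem bounds the actual risk and is
sharp up to one degree of freedom.

\begin{theorem} \label{th:gauss}
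Let Assumption (C) hold, let $\delta>0$, and let $\hat M$ be an efficient selector.
There is a constant $k$ such that, for arbitrarily large $n$, one can find $p$ with
$n\le p\le n^{1+\delta}$, a nonsingular $\Sigma$ whose entries have $O(p)$ binary
digits, and $\bbeta$ with $\|\bbeta\|_0\le k$, for which the Gaussian design satisfies
\begin{equation}
E\|X\hat{\bbeta}_{\hat M}-X\bbeta\|^2\ge(n-1)\sigma^2. \label{eq:main}
\end{equation}
\end{theorem}

With probability one, any $n$ columns of such a design are linearly independent.
This is the standing assumption of Abramovich \& Grinshtein (2010). By their
Theorem 3, the MAP selector with a suitable prior has risk $O(\sigma^2k\ln n)$ on
the same instances. The saturated model has risk exactly $n\sigma^2$. An efficient
selector therefore cannot be guaranteed to save more than one of the $n$ degrees of
freedom, although all but $k$ of them are superfluous. The expectation in
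(\ref{eq:main}) includes $X$, so the bound also holds for some fixed design in
general position.

\section{Computational aspects} \label{sec:comp}
The exponents above cannot be improved to $\delta=0$. The reason is a folklore
grouping device, used for parity learning by Buhrman, Garc\'{\i}a-Soriano \&
Matsliah (2010).

\begin{theorem} \label{th:upper}
There is a selector that computes at most $2^kp$ least squares fits and satisfies,
for every design and a universal constant $C$,
$$
\sup_{\|\bbeta\|_0\le k}E\|X\hat{\bbeta}_{\hat M}-X\bbeta\|^2
\le C\sigma^2\left(kp^{1-1/k}+\ln p\right).
$$
\end{theorem}

For a fixed $k$ and $p=n^{1+o(1)}$ this is $o(n\sigma^2)$. The best exponent of $p$
that an efficient selector attains is thus below one for every $k$, and it tends
to one as $k$ grows.

Theorems \ref{th:fixed} and \ref{th:gauss} cover stepwise and greedy selection,
and the supports of the Lasso and the Dantzig selector with any efficient tuning.
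They also cover any stochastic search stopped after polynomially many steps,
whatever its prior, starting point or moves. Under Assumption (C), none of them
obeys, for all designs, an oracle inequality with a factor $p^{1-\delta}$, whereas
the factor for the MAP selector is $\ln p$.

\section{Concluding remarks} \label{sec:disc}
The first conclusion is that conditions on the design are not an artifact of the
existing algorithms. The design-free guarantees of penalized least squares rest
entirely on exhaustive search. Allowing larger models does not recover any
substantial part of them.

The second concerns multicollinearity. For estimating the mean it is statistically
harmless and sometimes helpful. Computationally it can be as harmful as possible,
even when only a constant number of predictors matter.

The results have three limitations. They concern procedures that select a model,
and say nothing about estimators with dense coefficients that are not least
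squares fits. For those, Buhai, Ding \& Tiegel (2024) and Kelner {\em et al.} (2024)
give lower bounds of order $k^2$ under average-case conjectures, and Chandrasekaran,
Meka \& Stavropoulos (2025) give an efficient method for random supports. Next,
Assumption (C) is stronger than the assumption of Foster, Karloff \& Thaler (2015),
and we do not prove NP-hardness. Finally, the constant $k$ is large, and the sharp
bound (\ref{eq:main}), unlike Theorem \ref{th:fixed}, uses exponentially large
coefficients.

\section{Appendix}
We write $|x|=\|x\|_1$ for vectors and arrays, and
$$
\tau_s(x)=\min\{|x-z|:\|z\|_0\le s\}.
$$
Note that $\tau_0(x)=|x|$, that $\tau_s(x)$ does not increase with $s$, and that
$|\tau_s(x)-\tau_s(z)|\le|x-z|$. Without loss of generality $\sigma=1$.

\subsection{A hashing lemma}
Let $h_1,\ldots,h_g$ be independent uniformly random functions from $[U]$ to $[Q]$.
The corresponding {\em hash matrix} $H$ has rows indexed by $[g]\times[Q]$ and
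columns indexed by $[U]$, with $H_{(c,q),u}=\mathbb{I}\{h_c(u)=q\}$. Each column has
exactly $g$ ones. For a set $T$ of columns, let $\Gamma(T)$ be the set of rows in
which at least one of them has a one.

\begin{lemma} \label{lem:hash}
Fix $D\ge1$, $0<\alpha<1$ and an integer $g\ge8$ with $g>4D/\alpha$. Let $U\le Q^D$
and $K\le Q^{1-\alpha}$. With probability tending to one as $Q\to\infty$,
\begin{equation}
\tau_s(x)\le\tau_s(Hx)\quad\mbox{for all }s\ge0\mbox{ and all }x\mbox{ with }
\|x\|_0\le K. \label{eq:tail}
\end{equation}
\end{lemma}

\noindent{\em Proof.} Fix $T$ with $|T|=j\le K$, and reveal the $gj$ values
$h_c(u)$, $u\in T$, one at a time. Each falls into an already used row with
conditional probability at most $K/Q\le Q^{-\alpha}$. So at least $gj/4$ of them do
so with probability at most $2^{gj}Q^{-\alpha gj/4}$. There are at most $Q^{Dj}$
sets of size $j$, and $\sum_{j\ge1}(2^gQ^{D-\alpha g/4})^j\to0$. Hence, with
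probability tending to one,
\begin{equation}
|\Gamma(T)|>\tfrac34g|T|\quad\mbox{whenever }1\le|T|\le K. \label{eq:exp}
\end{equation}

Assume (\ref{eq:exp}). Let $F$ be the support of $x$, and let $J$ index the $s$
entries of $Hx$ that are largest in absolute value. Take a largest $T\subseteq F$,
possibly empty, with $|\Gamma(T)\setminus J|\le\frac58g|T|$. By (\ref{eq:exp}),
$g|T|/8\le s$, so $|T|\le s$. Let $I$ be the set of rows outside $J\cup\Gamma(T)$.
The maximality of $T$ gives
\begin{equation}
|\Gamma(T')\cap I|\ge\tfrac58g|T'|\quad\mbox{for all }T'\subseteq F\setminus T.
\label{eq:exp2}
\end{equation}
List $F\setminus T$ as $u_1,u_2,\ldots$ in decreasing order of $|x_u|$. Let $d_i$ be
the number of rows in $I$ that meet $u_i$ and none of $u_1,\ldots,u_{i-1}$. In each
row of $I$, bound $|Hx|$ from below by its first term minus the remaining terms.
Summing over these rows,
$$
\tau_s(Hx)\ge\sum_{w\in I}|(Hx)_w|\ge\sum_i(2d_i-g)|x_{u_i}|.
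$$
By (\ref{eq:exp2}), $\sum_{i\le j}(2d_i-g)\ge gj/4$ for every $j$. Summation by parts
shows that the right-hand side is at least $(g/4)\sum_i|x_{u_i}|$. This is at least
$\tau_s(x)$, since $|T|\le s$.
\newline $\Box$

\subsection{Proof of Theorem \ref{th:gap}}
Fix $r$ and $\delta$. Add at least $N$ new vertices to the graph and join them in
disjoint pairs, leaving at most one unpaired. This creates no $r$-clique. At the
cost of a constant factor in size, we may thus assume that $N=q^{2r}$, where $q$ is
a sufficiently large power of two, and that the set $E$ of ordered adjacent pairs has
$|E|\ge N/2-1$. We write $u\lesssim v$ if $u\le N^Cv$ for a constant $C$ depending
only on $r$ and $\delta$.

\medskip
\noindent{\sc Step 1. A polynomial gap.}
Put $Q=q^2$ and $g=8r+1$, and let $H$ be a hash matrix with $U=N=Q^r$ columns. By
Lemma \ref{lem:hash} with $D=r$ and $\alpha=1/2$, we may assume in the proof of
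part 2 that $H$ satisfies (\ref{eq:tail}) for vectors with at most $q$ nonzero
entries.

For each pair $\{i,j\}\subset[r]$ introduce an array $T^{ij}=T^{ji}$ with $r$
indices. Its $i$-th and $j$-th indices range over $[N]$, and the others range over
$[g]\times[Q]$. An entry is an unknown if its $i$-th and $j$-th indices are adjacent
vertices, and is zero otherwise. Let $x$ be the vector of all these unknowns. Its
length is
$$
p_0=\binom r2|E|(gQ)^{r-2}\le N^3.
$$
Write $H_i$ for the operator that applies $H$ to the $i$-th index of an array.
Operators acting on different indices commute. The $\ell_1$ operator norm of such an
operator equals that of its matrix. Let $Bx=0$ be the system
\begin{equation}
H_iH_jT^{ij}-H_1H_2T^{12}=0,\qquad\{i,j\}\ne\{1,2\}. \label{eq:base}
\end{equation}
The entries of $B$ are $0,\pm1$. It has fewer than $\binom r2(gQ)^r$ rows, and this
number is at most $p_0$ because $(gQ)^2\le|E|$. Finally, let $a'x$ be the sum of
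those entries of $T^{12}$ whose last $r-2$ indices all lie in $\{1\}\times[Q]$.
Clearly $|a'x|\le|x|$.

Suppose that $(v_1,\ldots,v_r)$ is a clique. Let $T^{ij}$ be the tensor product whose
$l$-th factor is $e_{v_l}$ for $l\in\{i,j\}$ and $He_{v_l}$ otherwise. Then
$H_iH_jT^{ij}=\bigotimes_lHe_{v_l}$ for all pairs. We obtain a zero-one vector $x^*$
with
\begin{equation}
Bx^*=0,\qquad a'x^*=1,\qquad|x^*|=k_0:=\binom r2g^{r-2}. \label{eq:honest}
\end{equation}

\begin{lemma} \label{lem:base}
If the graph has no $r$-clique, then there is $1\le\Lambda\lesssim1$ such that
$$
|x|\le\Lambda\left(\tau_q(x)+|Bx|\right)\quad\mbox{for all }x\in\mathbb{R}^{p_0}.
$$
\end{lemma}

\noindent{\em Proof.} The $\ell_1$ operator norm of $B$ is at most $r^2g^2$. Replacing
$x$ by its best $q$-term approximation, it therefore suffices to show that
$|x|\lesssim e:=|Bx|$ when $\|x\|_0\le q$.

Let $L_i\subseteq[N]$ be the set of vertices that occur as the $i$-th index of a
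nonzero entry of some $T^{ij}$, $j\ne i$. It has at most $q$ elements. By
(\ref{eq:tail}) with $s=0$, we have $|Hz|\ge|z|$ for all $z$ supported on $L_i$. So
the columns of $H$ indexed by $L_i$ have smallest singular value at least
$(gQ)^{-1/2}$, and their pseudo-inverse has $\ell_1$ operator norm at most $gQ$. Let
$G_i$ apply this pseudo-inverse to the $i$-th index, filling in zeros outside $L_i$.
By the definition of $L_i$,
\begin{equation}
G_iH_iT^{ij}=T^{ij}\qquad\mbox{for all }j\ne i. \label{eq:inv}
\end{equation}

Put $Y=H_1H_2T^{12}$, so that $|Y-H_iH_jT^{ij}|\le e$ for all pairs. Define
$$
\mu=G_1\cdots G_rY,
$$
an array indexed by $[N]^r$. By (\ref{eq:inv}), for every pair $\{i,j\}$,
$$
\Big|\mu-\Big(\prod_{l\ne i,j}G_l\Big)T^{ij}\Big|\lesssim e.
$$
The array subtracted here vanishes at every $(v_1,\ldots,v_r)$ for which $v_i$ and
$v_j$ are not adjacent. There is no clique, so every $r$-tuple has such a pair.
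Summing over the pairs gives $|\mu|\lesssim e$.

Again by (\ref{eq:inv}), the operator $H_iG_i$ fixes $H_iH_jT^{ij}$. Hence
$|H_iG_iY-Y|\lesssim e$ for each $i$, and telescoping yields
$$
|H_1\cdots H_r\mu-Y|=|(H_1G_1)\cdots(H_rG_r)Y-Y|\lesssim e.
$$
Thus $|Y|\lesssim e$. Finally, $T^{ij}=G_iG_jH_iH_jT^{ij}$ implies
$|T^{ij}|\lesssim|Y|+e\lesssim e$.
\newline $\Box$

\medskip
\noindent{\sc Step 2. Amplification.}
Put
$$
t=\lceil5/\delta\rceil,\qquad K=N^{t-1},\qquad\tilde g=8t+1,\qquad\ell=2rt,
\qquad{\cal W}=[\tilde g]\times[N^t].
$$
Let $\tilde H$ be a hash matrix with rows indexed by ${\cal W}$ and columns indexed by
${\cal W}\times[p_0]$. It has at most $N^{2t}$ columns. By Lemma \ref{lem:hash} with
$Q=N^t$, $D=2$ and $\alpha=1/t$, we may assume in the proof of part 2 that it satisfies
(\ref{eq:tail}) for vectors with at most $K$ nonzero entries.

The unknowns of the final system form $\ell$ layers $x^1,\ldots,x^\ell$. The layer
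$x^l$ consists of blocks $x^l_w\in\mathbb{R}^{p_0}$, one for each $w\in{\cal W}$.
Write $\nu^l=(a'x^l_w)_{w\in{\cal W}}$ and fix $w_0\in{\cal W}$. The system $Ax=b$ is
\begin{equation}
Bx^l_w=0\ \ \mbox{for all }l,w,\qquad\nu^1=e_{w_0},\qquad
\nu^{l+1}-\tilde Hx^l=0\ \ \mbox{for }l<\ell. \label{eq:final}
\end{equation}
The entries of $A$ are $0,\pm1$. Each block contributes $p_0$ unknowns and at most
$p_0$ equations, so $m\le p$. Moreover,
$$
N^t\le p=\ell\tilde gN^tp_0\le N^{t+4}.
$$
Hence $p^{1-\delta}\le K\le p$, and the construction takes time $N^{O(t)}$, with an
exponent that does not depend on $r$.

To prove part 1, take $x^*$ from (\ref{eq:honest}). Starting from $\nu^1=e_{w_0}$,
define recursively $x^l_w=\nu^l_wx^*$ and $\nu^{l+1}=\tilde Hx^l$. This is a
nonnegative integer solution of (\ref{eq:final}), for any choice of the hash
functions. It satisfies $|x^l|=k_0(\tilde gk_0)^{l-1}$. So part 1 holds with
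$k=(\tilde gk_0)^\ell$.

To prove part 2, suppose that there is no clique. Let $\|x\|_0\le K$ and put
$e=|Ax-b|$. We claim that, for all $l$ and all $s\ge1$,
\begin{equation}
\tau_{s-1}(\nu^l)\le\Lambda\left(\tau_{qs}(x^l)+e\right). \label{eq:rec}
\end{equation}
Indeed, let $J$ index the $qs$ entries of $x^l$ that are largest in absolute value.
At most $s-1$ blocks contain more than $q$ elements of $J$. For any other block,
$\tau_q(x^l_w)$ is at most the $\ell_1$ norm of its entries outside $J$. Applying
Lemma \ref{lem:base} to these blocks and summing the bounds on
$|\nu^l_w|\le|x^l_w|$ gives (\ref{eq:rec}).

Put $d_l=\tau_{q^{l-1}-1}(\nu^l)$. Since $q^\ell=N^t\ge K$, inequality (\ref{eq:rec})
with $s=q^{\ell-1}$ gives $d_\ell\le\Lambda e$. For $l<\ell$, property (\ref{eq:tail})
of $\tilde H$ gives
$$
\tau_{q^l}(x^l)\le\tau_{q^l-1}(x^l)\le\tau_{q^l-1}(\tilde Hx^l)\le d_{l+1}+e.
$$
Then (\ref{eq:rec}) with $s=q^{l-1}$ yields $d_l+e\le3\Lambda(d_{l+1}+e)$. On the other
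hand, $d_1=|\nu^1|\ge1-e$. Therefore $1\le(3\Lambda)^\ell e$, and
$$
\|Ax-b\|\ge p^{-1/2}(3\Lambda)^{-\ell}\ge p^{-C_1}
$$
for a suitable integer $C_1=C_1(r,\delta)$.
\newline $\Box$

\subsection{Proof of Theorem \ref{th:fixed}}
For the output of Theorem \ref{th:gap}, call a model $M$ a {\em witness} if
$\rank(A_M)\le K$ and the distance from $b$ to the span of $A_M$ is less than
$p^{-C_1}$. This can be checked in polynomial time in exact arithmetic. If the graph
has no $r$-clique, then with probability tending to one there is no witness.

Suppose that the theorem fails for $\hat M$ and $\delta$. Then for all $k$ and $C$, once $p$ is
large enough, the event $R(\hat M)<p^{1-\delta}$ has probability greater than $1/p$ on
every instance of the stated form.

Fix $r$ and apply Theorem \ref{th:gap} to a given graph. Run the selector on
$$
X=A,\qquad\by=p^{C_1+1}b+\bepsilon.
$$
The rounded data can be simulated in polynomial time, up to an exponentially small
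error in total variation. If the graph has an $r$-clique, they follow model
(\ref{eq:model}) with $\bbeta=p^{C_1+1}x$, where $x$ is the solution from part 1. Any
model with $R(M)<p^{1-\delta}$ then has rank less than $K$, and its span is within
$p^{-C_1-1/2}$ of $b$. So it is a witness.

Repeat the run $p^2$ times with independent noise, and report a clique if a witness
is found. For large $N$ the answer is correct with probability tending to one, and
the finitely many smaller graphs are handled by brute force. We have
$p=O(N^{C_0})$, and the degree in Definition \ref{def:eff} does not depend on $k$. The
total time is thus $O(N^{C'})$ with $C'$ independent of $r$, contrary to
Assumption (C).
\newline $\Box$

\subsection{Proof of Theorem \ref{th:gauss}}
Suppose that the theorem fails for $\hat M$ and $\delta$. Fix $r$ and apply Theorem
\ref{th:gap} with $\delta/(1+\delta)$ in place of $\delta$. Put $n=K$, so that
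$n\le p\le n^{1+\delta}$, and let
$$
\lambda=8^pp^{C_1},\qquad\eta=2^{-p}/\lambda,\qquad\Sigma=A'A+\eta^2I_p,\qquad
X=ZA+\eta W,
$$
where $Z$ and $W$ have independent standard normal entries. The rows of $X$ are
independent $N({\bf 0},\Sigma)$ vectors.

Assume first that the graph has an $r$-clique. Take $x$ from part 1 of Theorem
\ref{th:gap}, and let $\bbeta=\lambda x$ and $\by=X\bbeta+\bepsilon$. We show that the
selector returns a witness with probability greater than $n^{-3}$.

Let $M$ be a model with $|M|<n$ that is not a witness. Write $X=\tilde Z\tilde A$, where
$\tilde Z=(Z,W)$ and $\tilde A$ is $A$ stacked on top of $\eta I_p$. Let $v$ be the
component of $\tilde A\bbeta$ orthogonal to the columns of $\tilde A_M$. Looking only at
the first $m$ coordinates, we see that $\|v\|\ge\lambda p^{-C_1}=8^p$. The vector
$\tilde Zv\sim N({\bf 0},\|v\|^2I_n)$ is independent of $X_M$. Hence
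$\|X\bbeta-P_MX\bbeta\|/\|v\|$ has the $\chi$ distribution with $n-|M|\ge1$ degrees of
freedom, and is less than $4^{-p}$ with probability at most $4^{-p}$. A union bound
shows that, with probability at least $1-2^{-p}$, all such models satisfy
$$
\|X\bbeta-P_MX\bbeta\|^2\ge4^p.
$$
A model with $|M|\ge n$ almost surely spans $\mathbb{R}^n$ and has loss
$\|\bepsilon\|^2$. So, outside an event of probability $2^{-p}$, every model that is
not a witness has loss at least $\min(\|\bepsilon\|^2,4^p)$.

Let $\pi$ be the probability that $\hat M$ is a witness. Since
$E\|\bepsilon\|^4\le(n+1)^2$, the Cauchy--Schwarz inequality gives
$$
E\|X\hat{\bbeta}_{\hat M}-X\bbeta\|^2\ge n-(n+1)^24^{-p}-(n+1)\sqrt{\pi+2^{-p}}.
$$
By our supposition the left-hand side is less than $n-1$ for large $n$. This forces
$\pi>n^{-3}$.

It remains to generate the data without knowing $x$. Put
$\tilde{\by}=\lambda Zb+\bepsilon$, so that $\by=\tilde{\by}+2^{-p}Wx$. Conditioning on
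$Z$ and $W$, the total variation distance between $(X,\by)$ and $(X,\tilde{\by})$ is
at most $2^{-p}E\|Wx\|\le2^{-p}k\sqrt n$. Each entry of $(X,\tilde{\by})$ is normal with
standard deviation at least $\eta$. Generating $Z$, $W$ and $\bepsilon$ to polynomially
many digits therefore reproduces the rounded data, except with exponentially small
probability.

Now, for an arbitrary graph, run the selector on $n^4$ independent copies of
$(X,\tilde{\by})$, and report a clique if a witness is found. As in the proof of
Theorem \ref{th:fixed}, this contradicts Assumption (C).
\newline $\Box$

\subsection{Proof of Theorem \ref{th:upper}}
Split the predictors into $\lceil p^{1/k}\rceil$ groups of size at most
$\lceil p^{1-1/k}\rceil$. The candidate models are the nonempty unions of at most $k$
groups, and there are at most $2^kp$ of them. Let $\hat M$ be the candidate with the
smallest residual sum of squares. Some candidate $M_0$ contains the support of
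$\bbeta$, so $\|\by-X\hat{\bbeta}_{\hat M}\|\le\|\bepsilon\|$. Expanding the square,
$$
\|X\hat{\bbeta}_{\hat M}-X\bbeta\|^2\le4\max_M\|P_{M\cup M_0}\bepsilon\|^2,
$$
where the maximum is over the candidates. Each term in the maximum is chi-squared
with at most $d=4kp^{1-1/k}$ degrees of freedom. As $E\exp(\chi^2_d/4)=2^{d/2}$,
Jensen's inequality bounds the expected maximum by $2d\ln2+4\ln(2^kp)$.
\newline $\Box$

\section*{References}
\begingroup\small\parindent=0pt\parskip=3pt

Abramovich, F. \& Grinshtein, V. (2010). MAP model selection in Gaussian regression.
{\em Electron. J. Statist.} {\bf 4}, 932--949.

Amaldi, E. \& Kann, V. (1998). On the approximability of minimizing nonzero variables
or unsatisfied relations in linear systems. {\em Theoret. Comput. Sci.} {\bf 209}.

Arora, S., Babai, L., Stern, J. \& Sweedyk, Z. (1997). The hardness of approximate
optima in lattices, codes, and systems of linear equations. {\em J. Comput. System
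Sci.} {\bf 54}.

Berinde, R., Gilbert, A., Indyk, P., Karloff, H. \& Strauss, M. (2008). Combining
geometry and combinatorics: a unified approach to sparse signal recovery. {\em Proc.
Allerton}.

Bhattacharyya, A., Bonnet, \'E., Egri, L., Ghoshal, S., Karthik C. S., Lin, B.,
Manurangsi, P. \& Marx, D. (2021). Parameterized intractability of even set and
shortest vector problem. {\em J. ACM} {\bf 68}.

Bickel, P., Ritov, Y. \& Tsybakov, A. (2009). Simultaneous analysis of Lasso and
Dantzig selector. {\em Ann. Statist.} {\bf 37}.

Birg\'e, L. \& Massart, P. (2001). Gaussian model selection. {\em J. Eur. Math. Soc.}
{\bf 3}.

Buhai, R.-D., Ding, J. \& Tiegel, S. (2024). Computational-statistical gaps for
improper learning in sparse linear regression. {\em Proc. COLT}.

Buhrman, H., Garc\'{\i}a-Soriano, D. \& Matsliah, A. (2010). Learning parities in the
mistake-bound model. {\em Inform. Process. Lett.} {\bf 111}.

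Chandrasekaran, G., Meka, R. \& Stavropoulos, K. (2025). Sparse linear regression is
easy on random supports. arXiv:2511.06211.

Chen, J., Huang, X., Kanj, I. \& Xia, G. (2006). Strong computational lower bounds via
parameterized complexity. {\em J. Comput. System Sci.} {\bf 72}.

Duarte, M. \& Baraniuk, R. (2012). Kronecker compressive sensing. {\em IEEE Trans.
Image Process.} {\bf 21}.

Foster, D., Karloff, H. \& Thaler, J. (2015). Variable selection is hard. {\em Proc.
COLT}.

George, E. \& McCulloch, R. (1993). Variable selection via Gibbs sampling. {\em J. Amer.
Statist. Assoc.} {\bf 88}.

Gupte, A., Vafa, N. \& Vaikuntanathan, V. (2024). Sparse linear regression and lattice
problems. {\em Proc. TCC}.

Gupte, A. \& Vaikuntanathan, V. (2021). The fine-grained hardness of sparse linear
regression. Preprint.

Guruswami, V., Ren, X. \& Sandeep, S. (2024). Baby PIH: parameterized inapproximability
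of Min CSP. {\em Proc. CCC}.

Kelner, J., Koehler, F., Meka, R. \& Rohatgi, D. (2022). Distributional hardness against
preconditioned Lasso via erasure-robust designs. Preprint.

Kelner, J., Koehler, F., Meka, R. \& Rohatgi, D. (2024). Lasso with latents: efficient
estimation, covariate rescaling, and computational-statistical gaps. {\em Proc. COLT}.

Li, S., Lin, B. \& Liu, Y. (2024). Improved lower bounds for approximating parameterized
nearest codeword and related problems under ETH. {\em Proc. ICALP}.

Lin, B. (2018). The parameterized complexity of the $k$-biclique problem. {\em J. ACM}
{\bf 65}.

Lin, H., Mirrokni, V. \& Woodruff, D. (2026). The condition-number barrier in sparse
least squares. arXiv:2608.02588.

Natarajan, B. (1995). Sparse approximate solutions to linear systems. {\em SIAM J.
Comput.} {\bf 24}.

OpenAI (2026). Report on polynomial-factor hardness of the closest vector and nearest
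codeword problems.

Sipser, M. \& Spielman, D. (1996). Expander codes. {\em IEEE Trans. Inform. Theory}
{\bf 42}.

Zhang, Y., Wainwright, M. \& Jordan, M. (2014). Lower bounds on the performance of
polynomial-time algorithms for sparse linear regression. {\em Proc. COLT}.

\endgroup

\end{document}
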